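\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Constant Depth Algorithms for Real Root Counting and Quantifier Elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Counting the real roots of a polynomial in an interval is the exact predicate of subdivision algorithms for root isolation. Together with finding the signs of other polynomials at these roots, it is also the basic step of real quantifier elimination. Sturm's theorem solves the problem with a number of arithmetic operations that depends only on the degree $n$. Its parallel versions use determinants, and give depth $O(\log^2 n)$ and quantifier-free formulas of length $n^{O(\log n)}$.

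We give an algorithm of constant depth and polynomial size, valid for all coefficients in every real closed field. It takes the signs of a fixed list of $n^{O(1)}$ polynomials in the coefficients, each given by a constant depth formula. From these signs a constant depth threshold circuit recovers the number of real roots, their order, multiplicities and Thom encodings, and the signs of given polynomials at them. With fan-in two the depth is $O(\log n)$, which is optimal. More generally, a whole block of real quantifiers can be eliminated in constant depth. In particular, every statement with a bounded number of quantified variables, such as the nonnegativity of a polynomial, is equivalent to a quantifier-free formula of polynomial length.

The algorithm approximates no root and uses no separation bound. It makes the non-real roots cancel in an average of phases, by a complex version of Thom's lemma, and it evaluates this average using Ostrowski's theorem on the Newton diagram.
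\end{abstract}

\section{Introduction}

Let $f$ be a real polynomial of degree $n$. A subdivision algorithm isolates the real roots of $f$ by asking, for a sequence of intervals, whether the interval has no root or exactly one. Assuming exact arithmetic, Sharma and Batra \cite{SB} showed that $O(n\log n)$ subdivisions suffice, however close the roots are. They detect clusters of roots with Ostrowski's criterion and approach them by Newton iteration; see \cite{SM,BSSY} for related algorithms in the bit model.

The number of Newton steps still depends on the coefficients, and some such dependence is forced. For $f=(x^2-2)^2-\eps$, a point separating the two positive roots must tend to $\sqrt2$ as $\eps\to0$, and no rational function of $\eps$ over $\mathbb{Q}$ does so. What can be found at a cost depending on $n$ alone is the \emph{root table} of $f$ and further polynomials $g_1,\dots,g_s$. It has one row for each distinct real root $\alpha$ of $f$, in increasing order. The row gives the multiplicity of $\alpha$ and the signs of $f',\dots,f^{(n)},g_1,\dots,g_s$ at $\alpha$. The signs of the derivatives, called the Thom encoding of $\alpha$, single out the root just as an isolating interval does \cite{CR}. With $g_1=x-a$ and $g_2=b-x$, the table answers both questions of a subdivision algorithm for the interval $(a,b)$.

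This paper determines the parallel complexity of the root table. The relevant earlier results are the following.
\begin{enumerate}[(i)]
\item With exact arithmetic, the theorems of Sturm and Hermite reduce root counting to determinants \cite{BPR}. These have circuits of fan-in two and depth $O(\log^2n)$ \cite{Ber}, hence formulas of size $n^{O(\log n)}$. These are the best published bounds we know for counting real roots. Sign determination and quantifier elimination are parallelized along these lines in \cite{BKR,Ren}. General determinants have no formulas of constant depth and polynomial size \cite{LST}.
\item Andrews and Wigderson \cite{AW} obtained constant depth for the resultant, the gcd and the square-free decomposition. Their methods compute symmetric functions of the roots, and do not involve the order of the field.
\item For integer coefficients, root approximation is in NC \cite{Neff}, and has constant depth threshold circuits when the degree is fixed \cite{Jer}. Recently the existential theory of the reals was placed in the counting hierarchy \cite{Mei,OAI}, following the complex case \cite{AGS}. The univariate part of \cite{Mei} is the work closest to ours. It selects a real root of an integer polynomial in a constant number of rounds, by signs of derivatives or by hashing. It relies on rational approximations to the sign function. Their degree is dictated by a separation bound, and so grows with the length of the coefficients.
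\end{enumerate}

Such approximations are not available for arbitrary real coefficients. Consider $f=x^4-a$ as $a\to0^+$. No fixed rational function $R(a,x)$ tends to $1$ at the real roots and to $0$ at the other two, because $R(x^4,x)$ has a single limit at $x=0$. We therefore do not try to tell the roots apart. Instead we sum the \emph{phases} $h(\alpha)/|h(\alpha)|$ over all complex roots $\alpha$. In the example this sum is $4$ for $h=1$ and $0$ for $h=(f')^2$, and the average of the two is the number of real roots. In general we prove that
\begin{equation}\label{eq:main}
\sum_{\alpha\in\RR}\sgn g(\alpha)\;\approx\;\frac1{|W|}\sum_{w\in W}\sum_{\alpha}\frac{h_w(\alpha)}{|h_w(\alpha)|},
\qquad h_w=g\prod_{j=1}^n\bigl(f^{(j)}\bigr)^{2w_j},
\end{equation}
for a fixed list $W$ of polynomially many exponent vectors, once vanishing factors have been perturbed. The inner sum is not a rational function of the coefficients. It is, however, insensitive to the scale of each term, and the Newton diagram lets us treat all scales at once.

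Our results are these:
\begin{enumerate}[(i)]
\item The root table can be computed in constant depth and size $(ns)^{O(1)}$, over every real closed field (Theorem~\ref{thm:table}). With fan-in two, the depth of real root counting is therefore $\Theta(\log n)$ (Corollary~\ref{cor:depth}).
\item All sign vectors taken by $s$ polynomials of degree $d$ in $k$ variables can be listed in size $(sd)^{O(k^2)}$ and in a depth that is an absolute constant (Theorem~\ref{thm:multi}).
\item Eliminating $\omega$ blocks of quantifiers takes depth $O(\omega)$. If the number of quantified variables is bounded, there is an equivalent quantifier-free formula of polynomial length (Theorem~\ref{thm:qe}). To our knowledge this is new even for $\exists x\,f(x)=0$ and for $\forall x\,f(x)\ge0$.
\end{enumerate}

\section{Notation and Basic Results}

A \emph{formula} is a tree whose leaves are variables or rational numbers, and whose inner nodes are sums or products of any number of arguments. Its \emph{size} is the length of its encoding, which also bounds its degree. A \emph{threshold formula} is a Boolean formula with NOT gates and with AND, OR and majority gates of unbounded fan-in. In constant depth and polynomial size, threshold formulas can add, compare and sort polynomially many integers \cite{CSV}. At constant depth, formulas and circuits have polynomially related sizes.

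A \emph{sign scheme} with inputs $a=(a_1,a_2,\dots)$ has two parts. The \emph{tests} are polynomials $T_i\in\mathbb{Q}[a]$, given by formulas. The \emph{decoder} is a tuple of threshold formulas, which computes the output from the signs of the numbers $T_i(a)$. Thus a scheme neither divides nor branches. A family of formulas or of schemes is \emph{shallow} if its depth is bounded by an absolute constant, and it can be written down in time polynomial in the number of inputs.

We may substitute shallow formulas for the inputs of a shallow scheme. We may also run polynomially many shallow schemes side by side, and pass their outputs to a further decoder. The next lemma lists the remaining operations. They are standard, and part (ii) is from \cite{AW}; a proof is in the appendix.

\begin{lemma}\label{lem:tools}
\begin{enumerate}[(i)]
\item Suppose a formula of size $S$ has degree at most $e\ge1$ in each of $k$ chosen variables. Then each coefficient with respect to these variables has a formula of size $(e+1)^{O(k)}S^{O(1)}$, whose depth is larger by at most two.
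\item The elementary symmetric functions of $n$ numbers are shallow in their first $n$ power sums. If $f$ is monic with roots $\alpha_1,\dots,\alpha_n$ and $h$ is a polynomial, then the elementary symmetric functions of $h(\alpha_1),\dots,h(\alpha_n)$ are shallow in the coefficients of $f$ and $h$.
\item From a scheme with inputs $(a,\eps)$ one can construct a scheme with inputs $a$, polynomially larger and deeper by a constant, with the following property. Its output at each real $a$ is the output of the first scheme at $(a,\eps)$ for all sufficiently small $\eps>0$. The same holds with ``large'' in place of ``small''.
\end{enumerate}
\end{lemma}

The correctness of any one of our schemes is a first-order sentence about ordered fields. By Tarski's transfer principle it suffices to prove it over $\RR$, and we do so throughout. Sums and products over the roots of a polynomial count multiplicities.

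\subsection{Detecting Gaps Between Root Moduli}

Let $G=\sum_{k=0}^nE_ky^k$ be a real polynomial with $E_0E_n\ne0$, and let $\mu_1\le\dots\le\mu_n$ be the moduli of its roots. The \emph{Newton diagram} of $G$ is the lower convex hull of the points $(k,-\log|E_k|)$ with $E_k\ne0$. Let $\log\rho_k$ be its slope over $[k-1,k]$. For $0<k<n$, the $k$th \emph{deviation} is $\Delta_k=\rho_{k+1}/\rho_k$. Ostrowski \cite[p.~143]{Ost} (see also \cite[Section~2.1]{SB}) proved that $1/(2n)<\mu_k/\rho_k<2n$ for all $k$. Hence
\begin{equation}\label{eq:ost}
\frac{\Delta_k}{4n^2}<\frac{\mu_{k+1}}{\mu_k}<4n^2\Delta_k .
\end{equation}
For $\Lambda>1$, the condition $\Delta_k\ge\Lambda$ is equivalent to
\begin{equation}\label{eq:dev}
\bigl(\Lambda^{(k-i)(j-k)}E_i^{\,j-k}E_j^{\,k-i}\bigr)^2\le E_k^{2(j-i)}\qquad\text{for all } 0\le i<k<j\le n .
\end{equation}
Indeed, the case $i=0$, $j=n$ of \eqref{eq:dev} forces $E_k\ne0$. The inequalities then say that every slope from the $k$th point to a later one exceeds every slope from an earlier point to the $k$th by at least $\log\Lambda$. This holds exactly when the $k$th point is a vertex at which the slope of the diagram increases by at least $\log\Lambda$.

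\subsection{Detecting Non-real Roots}

Thom's lemma \cite[Prop.~2.28]{BPR} states that the signs of $f',\dots,f^{(n)}$ differ at distinct real roots $\alpha,\beta$ of $f$, and determine their order. Namely, let $j$ be the largest index at which the signs differ. Then $f^{(j+1)}$ has the same sign $\sigma\ne0$ at both roots, and $\alpha<\beta$ if and only if $\sigma\sgn f^{(j)}(\alpha)<\sigma\sgn f^{(j)}(\beta)$.

We need a version for complex roots. Its point is that the constant does not depend on the distance between the roots.

\begin{lemma}\label{lem:thom}
Let $\alpha\ne\beta$ be roots of a complex polynomial $f$ of degree $n$. For some $1\le j<n$,
\[
|f^{(j)}(\beta)-f^{(j)}(\alpha)|>\tfrac14|f^{(j)}(\alpha)| .
\]
In particular, if $f$ is real and $\alpha$ is a non-real root, then some $v=f^{(j)}(\alpha)$ is nonzero and satisfies $|(v/|v|)^2-1|>1/4$.
\end{lemma}
\begin{proof}
Put $d_i=f^{(i)}(\alpha)(\beta-\alpha)^i$. Choose $j\ge0$ so that $|d_{j+1}|$ is the largest of $|d_1|,\dots,|d_n|$; it is positive because $d_n\neq0$. By Taylor's formula,
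\[
(\beta-\alpha)^j\bigl(f^{(j)}(\beta)-f^{(j)}(\alpha)\bigr)=\sum_{m\ge1}\frac{d_{j+m}}{m!}.
\]
Since $\sum_{m\ge2}1/m!<3/4$, the right side has modulus greater than $|d_{j+1}|/4$. The left side vanishes for $j=0$. So $j\ge1$, and $|d_{j+1}|\ge|d_j|$ gives the first claim. For the second take $\beta=\bar\alpha$. Then $|v-\bar v|>|v|/4$, so $v\ne0$, and $(v/|v|)^2=v/\bar v$.
\end{proof}

We do not know which derivative works for which root. The following list of exponents handles all possibilities together.

\begin{lemma}\label{lem:bias}
In time $n^{O(1)}$ one can construct a list $W$ of vectors in $\mathbb{N}^n$, with entries at most $n^{O(1)}$, such that
\[
\Bigl|\frac1{|W|}\sum_{w\in W}u_1^{w_1}\cdots u_n^{w_n}\Bigr|\le\frac1{10n}
\]
for all $u_1,\dots,u_n$ on the unit circle with $\max_j|u_j-1|\ge1/4$.
\end{lemma}

This is a small-bias set in the sense of \cite{NN}. We construct it in the appendix by derandomized squaring \cite{RV,CMR}.

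\section{The Algorithm}\label{sec:alg}

The algorithm has three layers. The first approximates the inner sum in \eqref{eq:main}. For a monic real polynomial $p$ with nonzero roots $z_1,\dots,z_n$, define
\[
\Phi(p)=\sum_{i=1}^n\frac{z_i}{|z_i|}.
\]
Fix
\[
\eta=\frac1{100n},\qquad \tau=\Bigl(\frac{\eta}{2^{n+1}n}\Bigr)^2,\qquad\Lambda=\frac{4n^2}{\tau},
\]
and let $N$ be the least positive even integer with $(4n^2\Lambda)^{n/N}\le1+\eta$. Since $\log\Lambda=O(n)$, we have $N=O(n^3)$.

\begin{quote}
\texttt{Phase-Sum}$(p)$
\begin{enumerate}[1.]
\item Compute the real numbers $E_k,F_k$ defined by
\[
\prod_{i=1}^n\bigl(1+yz_i^N(1+\theta z_i)\bigr)\equiv\sum_{k=0}^n(E_k+\theta F_k)y^k\pmod{\theta^2}.
\]
\item Let $K$ consist of $0$, $n$, and the indices $k$ at which $\sum E_ky^k$ has deviation $\Delta_k\ge\Lambda$.
\item For consecutive elements $l<k$ of $K$, put
\[
Y=\frac{F_k}{E_k}-\frac{F_l}{E_l},\qquad r=\Bigl|\frac{E_k}{E_l}\Bigr|^{1/(N(k-l))},
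\]
and round $Y/r$ towards zero to a multiple of $\eta$.
\item Return the sum of the rounded values.
\end{enumerate}
\end{quote}

Some comments on the steps:
\begin{description}
\item[Step 1.] This is the tangent Graeffe transform \cite{MZ}. Taking $N$th powers turns a small relative gap between two moduli into one that the Newton diagram can see.
\item[Step 2.] The set $K$ cuts the roots into groups of nearly equal modulus. The gaps between groups may be arbitrarily large.
\item[Step 3.] The number $Y$ approximates the sum of a group, and $r$ approximates its modulus. Neither is computed. Only the rounded quotient is needed, and Section~\ref{sec:cx} finds it by sign tests.
\end{description}

\begin{lemma}\label{lem:phase}
If $p$ is monic and real with $p(0)\ne0$, then \textup{\texttt{Phase-Sum}}$(p)$ is within $1/10$ of $\Phi(p)$. In Step~3 we always have $E_kE_l\ne0$ and $|Y/r|\le n+1$.
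\end{lemma}
\begin{proof}
Order the roots so that $|z_1|\ge\dots\ge|z_n|$, and put $z_{n+1}=0$. The roots of $\sum E_ky^k$ have moduli $\mu_k=|z_k|^{-N}$. By \eqref{eq:ost}, for $0<k<n$,
\begin{equation}\label{eq:gap}
|z_{k+1}/z_k|^N\le\tau\ \text{ if }k\in K,\qquad |z_k/z_{k+1}|^N\le4n^2\Lambda\ \text{ if }k\notin K .
\end{equation}
Write $P_k=(z_1\cdots z_k)^N$ and $s_k=z_1+\dots+z_k$.

\medskip\noindent\textbf{Claim 1:} For $k\in K$ we have $|E_k/P_k-1|\le\eta$ and $|F_k/E_k-s_k|\le\eta|z_{k+1}|$.

For $k=0$ and $k=n$ both left sides vanish. Let $0<k<n$. For a $k$-element set $I\subset\{1,\dots,n\}$, put $\pi_I=P_k^{-1}\prod_{j\in I}z_j^N$ and $s_I=\sum_{j\in I}z_j$. With sums over all $I\ne\{1,\dots,k\}$,
\[
\frac{E_k}{P_k}=1+\sum_I\pi_I,\qquad \frac{F_k-s_kE_k}{P_k}=\sum_I\pi_I(s_I-s_k).
\]
Fix such an $I$, and let $i\le k$ be the least index missing from it. Match the missing indices, which are at most $k$, with the added ones, which exceed $k$. This gives $|\pi_I|\le|z_{k+1}/z_i|^N\le\tau$. All missing and added indices are at least $i$, so $|s_I-s_k|\le n|z_i|$. Therefore
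\[
|\pi_I(s_I-s_k)|\le n|z_{k+1}|\,|z_{k+1}/z_i|^{N-1}\le n\sqrt\tau\,|z_{k+1}| .
\]
There are fewer than $2^n$ sets $I$. Hence $|E_k/P_k-1|\le2^n\tau\le\eta$, and then $|F_k/E_k-s_k|\le2^{n+1}n\sqrt\tau|z_{k+1}|=\eta|z_{k+1}|$.

\medskip\noindent\textbf{Claim 2:} For consecutive $l<k$ in $K$ and $l<i\le k$, we have $\bigl||z_i|/r-1\bigr|\le3\eta$.

By \eqref{eq:gap} and the choice of $N$, the moduli $|z_{l+1}|,\dots,|z_k|$ are within a factor $1+\eta$ of each other. So they are within this factor of their geometric mean $|P_k/P_l|^{1/(N(k-l))}$. By Claim~1, the ratio of $|E_k/E_l|$ to $|P_k/P_l|$ lies between $(1-\eta)^2$ and $(1-\eta)^{-2}$. As $N(k-l)\ge2$, the ratio of $r$ to the geometric mean lies between $1-\eta$ and $(1-\eta)^{-1}$. Thus $|z_i|/r$ lies between $\frac{1-\eta}{1+\eta}$ and $\frac{1+\eta}{1-\eta}$, which proves the claim.

\medskip
By the two claims, $|Y-(s_k-s_l)|\le2\eta|z_{l+1}|\le3\eta r$, and $\bigl|z_i/r-z_i/|z_i|\bigr|\le3\eta$ for $l<i\le k$. Hence
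\[
\Bigl|\frac Yr-\sum_{l<i\le k}\frac{z_i}{|z_i|}\Bigr|\le6\eta(k-l).
\]
In particular $|Y/r|\le n+1$. Rounding adds at most $\eta$ for each group, so the total error is at most $7\eta n<1/10$.
\end{proof}

The second layer implements \eqref{eq:main}. From here to the end of the section, $f$ is monic and real with roots $\alpha_1,\dots,\alpha_n$, and $\eps>0$ is an additional input. It will be removed by Lemma~\ref{lem:tools}(iii).

\begin{quote}
\texttt{Query}$(f,\gamma)$
\begin{enumerate}[1.]
\item For each $w\in W$, put $h_w=\gamma\prod_{j=1}^n(f^{(j)}+\eps)^{2w_j}$ and compute $p_w=\prod_{i=1}^n(x-h_w(\alpha_i))$.
\item Return the integer nearest to the average of \texttt{Phase-Sum}$(p_w)$ over $w\in W$.
\end{enumerate}
\end{quote}

\begin{lemma}\label{lem:query}
Let $\eps$ be sufficiently small in terms of $f$, and let $\gamma\in\RR[x]$ vanish at no complex root of $f$. Then \textup{\texttt{Query}}$(f,\gamma)=\sum_{\alpha_i\in\RR}\sgn\gamma(\alpha_i)$.
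\end{lemma}
\begin{proof}
For small $\eps$, no number $f^{(j)}(\alpha_i)+\eps$ is zero. Let $u_{ij}$ be the square of its phase. Then $p_w$ is real, $p_w(0)\ne0$, and
\[
\frac1{|W|}\sum_{w\in W}\Phi(p_w)=\sum_{i=1}^n\frac{\gamma(\alpha_i)}{|\gamma(\alpha_i)|}\cdot\frac1{|W|}\sum_{w\in W}\prod_{j=1}^nu_{ij}^{w_j}.
\]
If $\alpha_i$ is real, then every $u_{ij}$ equals $1$, and the $i$th term is $\sgn\gamma(\alpha_i)$. If $\alpha_i$ is not real, then Lemma~\ref{lem:thom} and continuity give a $j$ with $|u_{ij}-1|>1/4$ for all small $\eps$. By Lemma~\ref{lem:bias}, the $i$th term then has modulus at most $1/(10n)$. Together with Lemma~\ref{lem:phase}, this shows that the average in Step~2 is within $1/5$ of the stated integer.
\end{proof}

The third layer recovers the individual sign vectors from such sums. The method of \cite{BKR} does this in logarithmically many adaptive rounds. We use a single round, treating the sums as Fourier coefficients of a sparse function, as in \cite{GL,KM}.

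Assume that the list $g_1,\dots,g_s$ contains $f',\dots,f^{(n)}$, and put $m=2s$. Let $\FF$ be the field of order $2^\ell$, where $\ell$ is least with $2^\ell>mn^2$, and identify it with $\FF_2^\ell$. For $\xi\in\FF$, define the $\FF_2$-linear map
\[
H_\xi:\FF_2^m\to\FF,\qquad H_\xi(b)=\sum_{i=1}^mb_i\xi^{i-1}.
\]
Let $e_1,\dots,e_m$ be the unit vectors of $\FF_2^m$.

\begin{quote}
\texttt{Root-Table}$(f;g_1,\dots,g_s)$
\begin{enumerate}[1.]
\item Let $\gamma_1,\dots,\gamma_m$ be the polynomials $g_i\pm\eps$. For $v\in\FF_2^m$, write $Q(v)$ for \texttt{Query}$(f,\prod_{i:v_i=1}\gamma_i)$.
\item For all $\xi,c\in\FF$ and $v\in\{0,e_1,\dots,e_m\}$, compute
\[
A_{\xi,c}(v)=2^{-\ell}\sum_{y\in\FF_2^\ell}(-1)^{\langle y,c\rangle}\,Q(v+H_\xi^{T}y).
\]
\item Whenever $A_{\xi,c}(0)>0$ and $|A_{\xi,c}(e_i)|=A_{\xi,c}(0)$ for all $i$, create a row with multiplicity $A_{\xi,c}(0)$, in which $\gamma_i$ has the sign of $A_{\xi,c}(e_i)$.
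\item In each row, give $g_i$ the average of the signs of $g_i+\eps$ and $g_i-\eps$. Delete repeated rows, and sort the rest by Thom's lemma.
\end{enumerate}
\end{quote}

\begin{theorem}\label{thm:correct}
For all sufficiently small $\eps>0$, \textup{\texttt{Root-Table}} outputs the root table of $f$ and $g_1,\dots,g_s$.
\end{theorem}
\begin{proof}
For small $\eps$, no $\gamma_i$ vanishes at a complex root of $f$, and the rule in Step~4 gives the correct sign of $g_i$ at every real root. For a real root $\alpha$, define $b(\alpha)\in\FF_2^m$ by $\sgn\gamma_i(\alpha)=(-1)^{b_i(\alpha)}$. By Thom's lemma, distinct real roots have distinct vectors $b(\alpha)$.

Lemma~\ref{lem:query} gives $Q(v)=\sum_{\alpha\in\RR}(-1)^{\langle v,b(\alpha)\rangle}$. By orthogonality of characters,
\[
A_{\xi,c}(v)=\sum_{\alpha\in\RR:\ H_\xi b(\alpha)=c}(-1)^{\langle v,b(\alpha)\rangle}.
\]
So the condition in Step~3 holds exactly when the roots with $H_\xi b(\alpha)=c$ form a nonempty set on which $b$ is constant. This means that the set is a single root, and the row created is then the row of that root.

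Two distinct vectors have the same image under $H_\xi$ for fewer than $m$ values of $\xi$. There are fewer than $n^2$ pairs of roots, and $|\FF|>mn^2$. Hence some $H_\xi$ separates all the real roots, and every row is created.
\end{proof}

\section{Complexity Analysis}\label{sec:cx}

We first show that the whole algorithm is a single shallow scheme.

\begin{theorem}\label{thm:table}
There is a shallow sign scheme whose inputs are the coefficients of polynomials $f,g_1,\dots,g_s$ of degree at most $n$, and which outputs their root table whenever $f\ne0$. It is correct over every real closed field.
\end{theorem}
\begin{proof}
Consider \texttt{Phase-Sum}. Apply Lemma~\ref{lem:tools}(ii) to $p$ and $h=x^N(1+\theta x)$, and extract the coefficients of $\theta^0$ and $\theta^1$. This shows that all $E_k$ and $F_k$ are shallow. The tests \eqref{eq:dev} determine $K$.

For every pair $l<k$, put $U=F_kE_l-F_lE_k$ and $\nu=2N(k-l)$. If $l,k$ are consecutive in $K$, then $Y$ has the sign of $UE_kE_l$. Moreover, for an integer $t\ge1$,
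\[
|Y/r|\ge t\eta\iff U^{\nu}E_l^2-(t\eta)^{\nu}E_k^2(E_kE_l)^{\nu}\ge0 .
\]
We include these tests for all pairs $l<k$ and all $t\le(n+1)/\eta$. They are shallow because $\nu=O(n^4)$. The decoder selects the consecutive pairs of $K$. For each of them it counts the values of $t$ that pass, which gives the rounded value of $|Y/r|$ in units of $\eta$. It then adds these counts with their signs. So \texttt{Phase-Sum} is a shallow scheme.

In \texttt{Query}, the coefficients of $h_w$ and $p_w$ are shallow by Lemmas~\ref{lem:tools} and~\ref{lem:bias}. There are $n^{O(1)}$ calls to \texttt{Phase-Sum}, followed by an addition and by comparisons. \texttt{Root-Table} makes at most $4^\ell(m+1)=(ns)^{O(1)}$ calls to \texttt{Query}, on products that are fixed in advance. Its remaining steps are additions, comparisons and one sort. Hence \texttt{Root-Table} is a shallow scheme in the coefficients and $\eps$. Theorem~\ref{thm:correct} and Lemma~\ref{lem:tools}(iii) prove the theorem for monic $f$.

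Now suppose that $f$ has degree $n'\ge1$ and leading coefficient $c$. Replace $f$ by the monic polynomial $c^{n'-1}f(x/c)$. Replace each polynomial $g$ whose signs are wanted by $c^{2n}g(x/c)$, and add the derivatives of the new $f$ to the list. The new coefficients are monomials in the old ones. The roots are multiplied by $c$ and the signs are unchanged, so it only remains to reverse the table if $c<0$. We do this for every $n'\le n$ side by side, and the decoder finds the true degree from the signs of the coefficients. A nonzero constant $f$ has the empty table.
\end{proof}

An \emph{arithmetic network} is a circuit with the four arithmetic operations, sign tests, Boolean gates, and gates that select one of two numbers according to a bit.

\begin{corollary}\label{cor:depth}
The real roots of a polynomial of degree $n$ can be counted by an arithmetic network of fan-in two, size $n^{O(1)}$ and depth $O(\log n)$. Every such network, of any size, has depth at least $\log_2n$.
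\end{corollary}
\begin{proof}
Sums, products and majorities of $n^{O(1)}$ arguments have circuits of fan-in two, polynomial size and depth $O(\log n)$. This gives the upper bound.

The lower bound is a standard degree argument (cf.\ \cite{Cuc}). Let $n\ge2$ and $f=x^n-ax+b$. In a network of depth $\kappa$, each gate computes one of finitely many rational functions of $(a,b)$, with numerator and denominator of degree at most $2^\kappa$. So the output is locally constant away from the zeros of finitely many nonzero polynomials of degree at most $2^\kappa$.

The number of real roots changes across the arc $(a,b)=(nt^{n-1},(n-1)t^n)$, $t>0$, on which $f$ has the double root $t$. One of the polynomials must therefore vanish on the arc. But the monomials $a^ib^j$ with $i<n$ have distinct degrees in $t$. Hence $2^\kappa\ge n$.
\end{proof}

\subsection{Bound for Several Variables}

We now let $k$ denote the number of variables. The reduction to one variable follows the critical point method \cite{Ren,BPR}, with a rational univariate representation \cite{Rou}. The trace formula \eqref{eq:trace} and the identity \eqref{eq:rur} are used in the same way in \cite{Mei}. What is new is that the reduction ends in Theorem~\ref{thm:table}.

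We need the following known formula \cite{AY,CDS}. Let $r_1,\dots,r_k$ be polynomials in $x=(x_1,\dots,x_k)$ of total degree less than $D$. The system $x_i^D=r_i(x)$, $1\le i\le k$, has $M=D^k$ complex solutions $z_1,\dots,z_M$, counted with multiplicity. Let $J$ be the Jacobian determinant of the polynomials $x_i^D-r_i$. For a polynomial $h$, the sum $\sum_\nu h(z_\nu)$ is the coefficient of $(x_1\cdots x_k)^{-1}$ in
\[
hJ\prod_{i=1}^k\sum_{j_i\ge0}\frac{r_i^{j_i}}{x_i^{D(j_i+1)}} .
\]
The term with indices $j_1,\dots,j_k$ has total degree at most $\deg h-k-\sum j_i$. So if $\deg h\le e$, then only indices $j_i\le e$ contribute, and
\begin{equation}\label{eq:trace}
\sum_{\nu=1}^Mh(z_\nu)=\bigl[(x_1\cdots x_k)^{D(e+1)-1}\bigr]\;hJ\prod_{i=1}^k\sum_{j=0}^{e}r_i^jx_i^{D(e-j)},
\end{equation}
where the bracket extracts a coefficient.

\begin{theorem}\label{thm:multi}
Let $d\ge2$. In time $(sd)^{O(k^2)}$ one can construct a sign scheme, of depth bounded by an absolute constant, with the following property. Over every real closed field $R$, given the coefficients of $g_1,\dots,g_s\in R[x_1,\dots,x_k]$ of degree at most $d$, it lists the vectors $(\sgn g_1(x),\dots,\sgn g_s(x))$ that occur for $x\in R^k$.
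\end{theorem}
\begin{proof}
We use four positive parameters $\delta,\eps,t,c$. The first two are small and the last two are large. Each is chosen in terms of the input and the earlier parameters.

\medskip\noindent\textbf{Step 1: passing to open sets.}
Let $\mathcal L$ consist of $1-\delta\|x\|^2$ and the polynomials $g_i\pm\delta$ and $g_i\pm\eps$, where $\eps<\delta$. Call $x\in\RR^k$ \emph{decisive} if $\delta\|x\|^2<1$ and, for each $i$, either $|g_i(x)|<\eps$ or $|g_i(x)|>\delta$. The $i$th \emph{rounded sign} of $x$ is $0$ in the first case and $\sgn g_i(x)$ in the second. The signs of $\mathcal L$ at $x$ determine whether $x$ is decisive, and its rounded signs.

For each sign vector $\sigma$ that occurs, fix a point $x_\sigma$ where it occurs. For small $\delta$, every $x_\sigma$ is decisive with rounded signs $\sigma$, and no member of $\mathcal L$ vanishes there.

Suppose instead that $\sigma$ does not occur. The conditions $\delta\|x\|^2\le1$ and $\sigma_ig_i(x)\ge\delta$, for all $i$ with $\sigma_i\ne0$, define a compact set. It is empty, or else $\max_{\sigma_i=0}|g_i|$ has a positive minimum on it. So for small $\eps$, no decisive point has rounded signs $\sigma$.

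\medskip\noindent\textbf{Step 2: passing to a finite set.}
Let $P$ be the product of the members of $\mathcal L$, so that $\deg P\le4sd+2$. Put $D=8sd+5$ and
\[
H=tP^2-\frac1{D+1}\sum_{i=1}^kx_i^{D+1}.
\]
Let $\Omega_\sigma$ be the connected component of $\{P\ne0\}$ that contains $x_\sigma$. It is open and bounded, and all its points are decisive with rounded signs $\sigma$. On its boundary $H\le0$, because $D+1$ is even. For large $t$ we have $H(x_\sigma)>0$ for every $\sigma$, so $H$ has a critical point in each $\Omega_\sigma$.

The critical points are the solutions of $x_i^D=r_i$, where $r_i=t\,\partial(P^2)/\partial x_i$ has degree less than $D$. Thus the vectors we want are exactly the rounded signs of the decisive real solutions of this system.

\medskip\noindent\textbf{Step 3: passing to one variable.}
For large $c$, the linear form $\lambda(x)=\sum_ic^{i-1}x_i$ takes distinct values at distinct complex solutions. For $\gamma\in\mathcal L$, define $q$ and $q_\gamma$ by
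\[
\prod_{\nu=1}^M\bigl(y-\lambda(z_\nu)-\theta\gamma(z_\nu)\bigr)\equiv q(y)-\theta q_\gamma(y)\pmod{\theta^2}.
\]
If $\lambda(z)$ is real for a solution $z$, then $\lambda(\bar z)=\lambda(z)$, and so $z$ is real. Hence the real roots of $q$ correspond to the real solutions.

Let $\alpha=\lambda(z)$ be a root of multiplicity $j$, and write $q=(y-\alpha)^j\tilde q$. Then $q_\gamma\equiv j\gamma(z)(y-\alpha)^{j-1}\tilde q$ modulo $(y-\alpha)^j$, and so
\begin{equation}\label{eq:rur}
q_\gamma^{(j-1)}(\alpha)=\gamma(z)\,q^{(j)}(\alpha),\qquad q^{(j)}(\alpha)\ne0 .
\end{equation}
Therefore the root table of $q$ and the polynomials $q_\gamma^{(j)}$, for $\gamma\in\mathcal L$ and $0\le j<M$, gives the signs of $\mathcal L$ at every real solution.

\medskip\noindent\textbf{Step 4: the cost.}
Apply \eqref{eq:trace} to $h=(\lambda+\theta\gamma)^j$ for $j\le M$, with $e=Md$. Expand $J$ as a sum of $k!$ products. The polynomial on the right of \eqref{eq:trace} then has a formula of constant depth and size $(sd)^{O(k^2)}$. Its degree in each $x_i$ is $(sd)^{O(k)}$. By Lemma~\ref{lem:tools}(i) and (ii), the coefficients of $q$ and $q_\gamma$ have formulas of constant depth and size $(sd)^{O(k^2)}$ in the input and the four parameters.

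Substitute these formulas into the scheme of Theorem~\ref{thm:table}, and let the decoder output the rounded signs of the decisive solutions. Finally remove $c,t,\eps,\delta$, in this order, by Lemma~\ref{lem:tools}(iii).
\end{proof}

\subsection{Bound for Quantifier Elimination}

The tests of a sign scheme form a fixed list of polynomials. They can therefore serve as the input polynomials for the next block of quantifiers.

\begin{theorem}\label{thm:qe}
Let $\Psi$ be the statement $Q_1x^{(1)}\cdots Q_\omega x^{(\omega)}\,B$, where each $Q_i$ is $\exists$ or $\forall$, and each block $x^{(i)}$ has at most $k$ variables. Here $B$ is a Boolean formula of size $b$ and depth $\kappa$ in the signs of $s$ polynomials in the quantified variables. These polynomials have degree at most $d$, where $d\ge2$, and their coefficients are the free variables of $\Psi$. For some $S=(sd)^{(2k)^{O(\omega)}}$, one can construct in time $(Sb)^{O(1)}$:
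\begin{enumerate}[(i)]
\item a sign scheme of size at most $Sb$ and depth $\kappa+O(\omega)$ that decides $\Psi$;
\item a quantifier-free formula in the language of ordered rings, of length at most $Sb$, that is equivalent to $\Psi$.
\end{enumerate}
Both are valid over every real closed field.
\end{theorem}
\begin{proof}
We eliminate the blocks from the inside out. At each stage, the quantifier-free part is a threshold formula $B'$ in the signs of at most $S'$ polynomials, each with a formula of size at most $S'$. Initially $B'=B$ and $S'=(sd)^{O(\omega k)}$.

By Lemma~\ref{lem:tools}(i), the coefficients of these polynomials with respect to the innermost block have formulas of size $S'^{\,O(k)}$. Substitute them into the scheme of Theorem~\ref{thm:multi}, taking both $s$ and $d$ equal to $S'$. For an existential block, take the disjunction of $B'$ over the sign vectors listed by this scheme. For a universal block, take the conjunction. Empty places in the list are marked by a flag and ignored.

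This step replaces $S'$ by $S'^{\,O(k^2)}$, multiplies the size of $B'$ by $S'^{\,O(k^2)}$, and adds a constant to the depth. After $\omega$ steps we obtain (i).

For (ii), first replace each decoder by formulas over AND, OR and NOT. Their size remains polynomial, because the decoder has constant depth and majority has circuits of logarithmic depth. It remains to remove the rational constants from each test $T$. Let $C>0$ be a common denominator of these constants, and let $|T|$ be the number of leaves of $T$. By induction on the formula, $C^{|T|}T$ has a formula with integer constants: at a sum $T=\sum T_i$, multiply the formula for $C^{|T_i|}T_i$ by $C^{|T|-|T_i|}$. The new formula is polynomially larger and has the same sign. An integer with $j$ bits is a term of length $O(j)$ in $0,1,+,-,\times$.
\end{proof}

\begin{corollary}
For fixed $k$, the statements ``$f$ has a real zero'' and ``$f$ is nonnegative'', for a polynomial $f$ of degree $n$ in $k$ variables, are equivalent to quantifier-free formulas of length $n^{O(1)}$ in the coefficients of $f$.
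\end{corollary}

In these formulas the polynomials are written as nested sums and products. They are not expanded into monomials.

\section{Concluding Remarks}

The exact exclusion and inclusion predicates of a subdivision algorithm, and more generally the whole order structure of the real roots, can be computed in constant depth at a size that depends only on the degree. Two facts make this possible. Some derivative has a visibly non-real phase at each non-real root, however close that root is to the real axis. And the Newton diagram separates all scales at once, so the geometry of the clusters never enters the cost.

The exponent in Theorem~\ref{thm:table} is large, mainly because of Lemma~\ref{lem:bias}, and we make no claim of practical efficiency. The algorithm avoids the Sturm sequence, and does not show that the subresultants themselves have shallow formulas. In several variables, our size $(sd)^{O(k^2)}$ exceeds the sequential cost $(sd)^{O(k)}$ of \cite{Ren,BPR}. The loss comes from extracting the coefficient in \eqref{eq:trace}, and we do not know whether it can be avoided at constant depth.

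\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:tools}]
(i) By interpolation, each coefficient is a fixed rational linear combination of the values of the formula on the grid $\{0,\dots,e\}^k$. The weights are products of $k$ entries of an inverse Vandermonde matrix, so they have $(ek)^{O(1)}$ bits. In particular, derivatives of shallow formulas are shallow.

(ii) Let $p_j$ be the power sums. The $k$th elementary symmetric function is the coefficient of $t^k$ in
\[
\sum_{i=0}^n\frac1{i!}\Bigl(\sum_{j=1}^n(-1)^{j-1}\frac{p_jt^j}{j}\Bigr)^i,
\]
which is shallow by (i). For the second statement, write $t^nf(1/t)=1-u(t)$. For $j\ge1$, the sum $\sum_i\alpha_i^j$ is the coefficient of $t^j$ in $tu'(t)\sum_{i=0}^{j}u(t)^i$, so it is shallow. The sum $\sum_ih(\alpha_i)^j$ is a linear combination of these sums and of $n$, weighted by the coefficients of $h^j$. Now apply the first statement.

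(iii) Replace each test by its coefficients with respect to $\eps$, using (i). For small $\eps>0$, the test has the sign of its lowest nonzero coefficient, and is zero if there is none. For large $\eps$, use the highest nonzero coefficient. The decoder finds this sign in constant depth.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
Fix $u=(u_1,\dots,u_n)$ as in the statement, and write $u^w=\prod_ju_j^{w_j}$. The \emph{bias} of a list is the modulus of the average of $u^w$ over the list. The construction will not depend on $u$.

Start with the list of length $4n^2$ that contains the zero vector $2n^2$ times and each unit vector $2n$ times. Its average is $\frac1n\sum_j\frac{1+u_j}2$. If $|u_j-1|\ge1/4$, then $|1+u_j|/2\le\sqrt{1-1/64}\le1-1/128$. So the bias is at most $1-1/(128n)$.

On every square number of vertices there is an explicit $8$-regular multigraph whose normalized adjacency matrix has norm at most $5\sqrt2/8$ on the functions of mean zero. This is the Gabber--Galil bound \cite[Thm.~8.2]{HLW}. For any $\mu\le1/8$, a suitable even power of this graph has norm at most $\mu$ on these functions. Its degree is a square and is $\mu^{-O(1)}$.

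Given a list $(w_x)$ of square length, put such a graph on its index set. Form the list of all sums $w_x+w_y$ over the directed edges $(x,y)$. Its length is again a square, and the largest entry at most doubles. To bound its bias, write $u^{w_x}=a+\psi(x)$, where $\psi$ has mean zero. The mean of $|\psi|^2$ is $1-|a|^2$. The new average is $a^2$ plus the mean of $\psi(x)\psi(y)$ over the edges. So a bound $\beta\le1$ on the bias is replaced by
\[
\beta^2+\mu(1-\beta^2).
\]

First apply this step with $\mu=1/8$. As long as $\beta\ge3/4$, it multiplies $1-\beta$ by $\frac78(1+\beta)>\frac32$. After $O(\log n)$ steps the bias is at most $3/4$, and each step has multiplied the length by a constant.

Then, starting from $\beta=3/4$, apply the step with $\mu=\beta^2/8$ and take $\frac98\beta^2$ as the new bound. This squares the number $\frac98\beta$, which starts at $27/32$. After $O(\log\log n)$ steps we have $\beta\le1/(10n)$. In this phase $\log(1/\mu)$ is $O(2^i)$ at the $i$th step, so the product of the degrees is $n^{O(1)}$.

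There are $O(\log n)$ steps in all. Hence the length of the list, its entries and the running time are all $n^{O(1)}$.
\end{proof}

\end{document}
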